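\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\numberwithin{equation}{section}

\title[An almost Lipschitz singularity for the 3D Muskat problem]{An almost Lipschitz singularity for the 3D Muskat problem in the stable regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth, finite energy solutions of the 3D Muskat problem which become singular in finite time without leaving the stable regime. The curvature blows up at a single point like a power of $T-t$, while the slope is at most $\exp(C\sqrt{|\log(T-t)|})$. In particular, the solution stays bounded in $C^\alpha$ for every $\alpha<1$. The singularity is the tip of a slender finger which sharpens along a family of solutions of an obstacle problem.
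\end{abstract}

\maketitle

\section{Introduction}

Two immiscible fluids of equal viscosity in a three dimensional porous medium move according to Darcy's law,
\begin{equation}
\partial_t\varrho+\dv(\varrho\bu)=0,\qquad \bu=-\nabla P-\varrho e_z,\qquad \dv\bu=0 .
\end{equation}
The configuration is stable when the interface is a graph $z=f(t,x)$ with the heavier fluid underneath. If the density jump is one and $\delta_hf(x)=f(x+h)-f(x)$, the interface solves
\begin{equation}\label{e:muskat}
\partial_tf=\mathcal M(f):=\frac1{4\pi}\,\mathrm{P.V.}\!\int_{\R^2}\frac{\delta_hf-h\cdot\nabla f}{(|h|^2+(\delta_hf)^2)^{3/2}}\,dh .
\end{equation}
This equation is parabolic and is locally wellposed in $H^k$, $k\ge4$ \cite{CG}. It is invariant under $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$, so the Lipschitz norm is critical.

Solutions are global under several scale invariant size conditions. Cameron \cite{Cam2} proved this for slopes below $5^{-1/2}$, building on the slope maximum principle of \cite{CCGRS} and on his 2D result \cite{Cam1}. Gancedo and Lazar \cite{GL} allow large slopes when the $\dot H^2$ norm is small. For large data, a 2D solution continues while its slope is bounded and uniformly continuous \cite{CGSV}. A periodic 3D solution is global if its slope stays bounded for long enough \cite{Cam3}.

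In the other direction, a graph can turn over while remaining a smooth curve \cite{CCFGL}, and it can lose smoothness afterwards, in the unstable regime \cite{CCFG}. Zlato\v s \cite{Zl} found singularities in the stable regime on the half-plane, for interfaces touching the bottom, and he points to stable singularities in the whole space as an outstanding problem. See \cite{GrL} for a survey. We prove the following.

\begin{theorem}\label{t:main}
For every integer $J\ge30$ there are $T>0$ and a radial solution $f$ of \eqref{e:muskat}, smooth on $[0,T)$ with values in every $H^k(\R^2)$, with the following properties.
\begin{enumerate}
\item[(a)] As $t\to T$, the maximal curvature of the interface is $(T-t)^{-J/2+o(1)}$.
\item[(b)] For all $t<T$ and $x\in\R^2$,
\[
|\nabla f(t,x)|\le C\exp\Big(C\sqrt{\log\big(2+(|x|+T-t)^{-1}\big)}\Big).
\]
\item[(c)] As $t\to T$, $f(t)$ converges locally uniformly, and smoothly away from the origin. The limit satisfies $(f(T,x)-f(T,0))/|x|\to+\infty$ as $x\to0$.
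\end{enumerate}
\end{theorem}

By (b), the solution is bounded up to time $T$ in $C^\alpha$ for all $\alpha<1$ and in $W^{1,p}_{loc}$ for all $p<\infty$. So none of these norms gives a continuation criterion, and neither does a bound $\|\nabla f\|_{L^\infty}\le C(T-t)^{-\delta}$, however small $\delta>0$ is. By (c), the slope does diverge. We do not decide whether a singularity can form with bounded slope, and we make no claim of stability.

\subsection{Proof outline}

Let $N$ be the Newtonian potential of the light fluid. If $N$ is a quadratic polynomial inside a finger of light fluid, then the finger rises rigidly. The difference between this polynomial and $N$ solves an obstacle problem with no sign condition. Global solutions are very rigid \cite{Sak,EFW}, but we find local ones shaped like a slender cone with a tip rounded at an arbitrarily small scale $c$. Their aperture decreases towards the tip, more slowly than any power of the scale.

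Near these fingers, $c^2$ behaves like a linear functional of the solution, and is therefore very smooth in time. We tune the initial data so that $c^2$ vanishes to order $J$ at time $T$. Then $c\ll T-t$, and the tip has time to relax to a stationary shape. This gives gains which are powers of $T-t$. Every constant that depends polynomially on the slope is smaller than any such power, so rather crude estimates suffice. The main one is an energy estimate for $\partial_t^{J+1}f$.

Blowup near a singular stationary solution, with a rate selected by shooting, goes back to Herrero and Vel\'azquez \cite{Ve,HV}; see also \cite{HR}. Our energy is the metric of Otto's gradient flow formulation \cite{Ot}, and we estimate it with Rellich identities as in \cite{JK}. We also borrow Caffarelli's barrier for directional monotonicity \cite{Caf2} and the nonlinear lower bounds of \cite{CV,CGSV}.

\subsection{Organization of the paper}
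\begin{itemize}
\item Section \ref{s:linear} proves the energy inequality for the linearized equation.
\item Section \ref{s:fingers} describes and constructs the stationary fingers.
\item Section \ref{s:setup} states the bootstrap assumptions and the two main propositions.
\item Sections \ref{s:basic}--\ref{s:energy} prove the a priori estimates.
\item Section \ref{s:force} prepares the initial data.
\item Section \ref{s:proof} carries out the shooting argument.
\end{itemize}

\subsection{Notation}

We write $X=(x,z)$ and $r=|x|$. Everything is axisymmetric, and \emph{affine} means of the form $a+bz$. A radial vector field is determined by its divergence, and we write $\dv^{-1}\phi=xr^{-2}\int_0^r\phi(s)s\,ds$. We set
\[
D=\{z\ge f(x)\},\qquad E=\R^3\setminus D,\qquad \Gamma=\partial D,\qquad n=(-\nabla f,1).
\]
Subscripts $+$ and $-$ denote traces from $D$ and $E$. Integrals over $\Gamma$ are taken with respect to $dx$. For balls $B_s\subset\R^3$ centered at the origin,
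\[
\|u\|_s=\frac1{|B_s|}\int_{B_s}|u|,\qquad [u]_s=\frac1s\int_{B_s\cap E}|\Delta u| .
\]

\section{The linearized equation}\label{s:linear}

Let $N$ be the Newtonian potential of $D$, so that $\Delta N=1_D$ and $N$ is asymptotic to the potential of a half-space. Let $S\phi$ be the single layer potential, $\Delta S\phi=\phi\,dx|_\Gamma$. Thus $S1=\partial_zN$. When the defining integrals diverge we subtract an affine function, which plays no role. The velocity is $\bu=(-\nabla_x\partial_zN,\Delta_xN)$, and
\[
\mathcal M(f)=n\cdot\bu_\pm=\dv\cB(f),\qquad
\cB(f)=\nabla_xN|_\Gamma=\frac1{4\pi}\,\mathrm{P.V.}\!\int\frac h{|h|^2}\,\mathcal A\Big(\frac{\delta_hf}{|h|}\Big)dh,
\]
where $\mathcal A(p)=p/\sqrt{1+p^2}$. Write $\bu'$ for the horizontal part of $\bu$. The derivative $\cT=D\cB(f)$ is
\begin{equation}\label{e:T}
\cT\phi=-(\nabla_xS\phi)_\pm-\phi\,\bu'_\pm .
\end{equation}
We put $\cT_0\phi=-(\nabla_xS\phi)_+$. Then $\dv\cT_0\phi=n\cdot(\nabla\partial_zS\phi)_+$.

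Let $p_\pm$ be the finite energy harmonic functions in $D$ and $E$ with $n\cdot\nabla p_\pm=\phi$, and set
\[
\|\phi\|_H^2=\int_D|\nabla p_+|^2+\int_E|\nabla p_-|^2 .
\]
Suppose $|\nabla f|\le L$ with $L\ge2$. Flattening the graph shows that this is the $\dot H^{-1/2}$ norm up to a factor $L^C$. In particular $\|\phi\|_H\le L^C\|\phi\|_{L^{4/3}}$ and $\|\nabla S\phi\|_{L^2(\R^3)}\le L^C\|\phi\|_H$.

\begin{lemma}\label{l:energy}
Let $\partial_tf=\mathcal M(f)+F$ and $\partial_t\phi=\dv(\cT\phi+Y)+Y'$. Suppose that on $\Gamma$ we have $\bu_+=b(t)e_z+\bu_1+\bu_2$, with $\|\bu_1\|_{L^\infty}+\|F\|_{L^\infty}\le L^{-C}$. Then
\[
\frac d{dt}\|\phi\|_H^2+L^{-C}\|\phi\|_{L^2}^2\le C\|\nabla\bu_2\|_{L^\infty}\|\phi\|_H^2+L^C\|Y\|_{L^2}^2+2\|Y'\|_H\|\phi\|_H .
\]
For a fixed graph, the same inequality without the $\bu_2$ term holds with $\cT_0$ in place of $\cT$.
\end{lemma}

\begin{proof}
For a vector field $V$ on $\Gamma$, let
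\[
\mathcal R_\pm(V)=\int_\Gamma\phi\,V\cdot\nabla p_\pm-\tfrac12(n\cdot V)|\nabla p_\pm|^2 .
\]
Extend $V$ independently of $z$. The divergence theorem gives $|\mathcal R_\pm(V)|\le C\|\nabla V\|_{L^\infty}\|\phi\|_H^2$. Taking $V=e_z$ gives $\|\nabla p_\pm\|_{L^2(\Gamma)}\le2\|\phi\|_{L^2}$. Conversely $\|\phi\|_{L^2}\le2L\|\nabla p_-\|_{L^2(\Gamma)}$.

First let $F,Y,Y'$ vanish. We have $\frac12\int_E|\nabla p_-|^2=\max_p\{\int_\Gamma\phi p-\frac12\int_E|\nabla p|^2\}$. Its time derivative is
\[
\int_\Gamma p_-\partial_t\phi+\partial_tf\big(\phi\,\partial_zp_--\tfrac12|\nabla p_-|^2\big).
\]
The formula for $D$ has the opposite sign. With $\Pi=\partial_zS\phi$, \eqref{e:T} gives $\partial_t\phi=n\cdot\nabla\Pi_\pm-\dv(\phi\bu'_\pm)$. The jump relations are
\[
\Pi_+-\Pi_-=\phi/|n|^2,\qquad \bu_+-\bu_-=e_z-n/|n|^2 .
\]
By Green's identity and $\partial_tf=n\cdot\bu_\pm$,
\[
\frac12\frac d{dt}\|\phi\|_H^2=-\int\frac{\phi^2}{|n|^2}+\mathcal R_-(\bu_-)-\mathcal R_+(\bu_+)
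=-\frac12\int_\Gamma|\nabla p_-|^2+\mathcal R_-(\bu_+)-\mathcal R_+(\bu_+).
\]
The part $be_z$ contributes nothing. The contributions of $\bu_1$ and $F$ are absorbed by the negative term. The sources contribute $\int(p_--p_+)(\dv Y+Y')$, and we integrate by parts in the first of them. For a fixed graph, repeat the computation with $\bu_+$ replaced by $0$ and $\bu_-$ by $n/|n|^2-e_z$.
\end{proof}

We will extend functions from $D$ to $\R^3$ by Stein's operator \cite[Ch.~VI]{St}, with a compactly supported kernel having ten vanishing moments. Call it $\cE$. It reproduces quadratic polynomials. For $m\le8$ it bounds $\nabla^m\cE\Phi$ by $\nabla^m\Phi$ in $L^p$, with constant $L^C$. It is local in scale: for an origin on $\Gamma$, the value at $X$ involves only points $X'$ with $L^{-C}\le|X'|/|X|\le L^C$. We define
\[
u[\phi]=S\phi-\cE(S\phi|_D).
\]
This function vanishes on $D$, and $\Delta u[\phi]=\phi\,dx|_\Gamma-1_E\,\Delta\cE(S\phi)$.

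\section{Stationary fingers}\label{s:fingers}

\subsection{Two lemmas on thin sets}

\begin{lemma}\label{l:thin}
Let $u$ be continuous in $B_s$ and vanish on a closed set $D$ with $D\cap B_s\subset\{r\le\theta s\}$. Put $\mathsf e=\|u\|_s/|\log\theta|+[u]_s$. For every affine $p$ and $M\ge4$ there is an affine $p'$ with
\[
\|u-p'\|_{s/M}\le CM^{-2}\|u-p\|_s+CM^3\mathsf e,\qquad \|p'-p\|_s\le C(\|u-p\|_s+\mathsf e).
\]
\end{lemma}

\begin{proof}
Take $s=1$. Write $u=u_1+u_2$, where $u_2$ solves $\Delta u_2=\Delta u$ in $B_1\setminus D$ with zero boundary values. Then $\|u_2\|_1\le C[u]_1$. Since $|u_1|$ is subharmonic, it is at most $C(\|u\|_1+[u]_1)$ on $B_{3/4}$. Let $u_3$ be harmonic in $B_{3/4}$ with the same boundary values as $u_1$. By the maximum principle,
\[
|u_1-u_3|\le C(\|u\|_1+[u]_1)\,|\log r|/|\log\theta| .
\]
Take for $p'$ the first order Taylor polynomial of $u_3$.
\end{proof}

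One consequence will be used twice. Suppose $u$ is relatively close to a constant $a$ at scale $s$, that $\theta$ is small, and that $[u]_s$ is negligible. Then $u$ is relatively close to a constant $a'\in[a/2,2a]$ at scale $s/M$. As long as these hypotheses persist, iteration gives
\begin{equation}\label{e:const}
C^{-1}(s'/s)^\delta|a|\le\|u\|_{s'}\le C(s/s')^\delta|a|\qquad(s'\le s),
\end{equation}
where $\delta$ is as small as we like if $\theta$ is small enough.

\begin{lemma}\label{l:mono}
For each $\kappa>0$ there are $\theta_0,r_0,C_\kappa$ with the following property. Let $v\in C^1(B_1)$ vanish with its gradient on a closed set $D\subset\{r\le\theta_0\}$, and let $\Delta v=q1_E$. Put $U=-\partial_zv$. Suppose that $|v|\le\theta_0$ somewhere in $B_{1/4}\cap\{r\le\theta_0\}$, and that
\[
\|U-\xi-\alpha z\|_1\le\theta_0\alpha,\qquad |\xi|\le4\alpha\le\theta_0,\qquad |q-1|+|\nabla q|\le\alpha^2 .
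\]
Then $\pm C_\kappa\alpha^{-1}U\ge v+|\nabla_xv|$ wherever $r\le r_0$, $|z|\le\frac14$ and $\pm(\xi+\alpha z)\ge\kappa\alpha$.
\end{lemma}

\begin{proof}
The axisymmetric function $v-r^2/4$ has a small Laplacian in $L^4$ and a small $z$-derivative, and it is small at one point. Hence it is small in $C^1(B_{1/2})$. Also $|U|\le C\alpha$ there, because $|U|$ is almost subharmonic.

Fix a point $X_0=(x_0,z_0)\in E$ as in the statement and a horizontal unit vector $e$. In the cylinder $\{r<2r_0,\ |z-z_0|<\kappa/2\}$ consider
\[
\Phi=\pm\frac{C'r_0}{\kappa\alpha}U-v-e\cdot\nabla v+\frac{|X-X_0|^2}{12}.
\]
It is superharmonic in $E$ and nonnegative on $D$. In the cylinder, $|v|+|\nabla_xv|\le Cr_0$. On the lateral side, interior estimates give $\pm U\ge\kappa\alpha/4$, so $\Phi\ge0$ there if $C'$ is large. On the top and bottom, the last term dominates if $r_0\ll\kappa^3$. Hence $\Phi(X_0)\ge0$.
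\end{proof}

\subsection{The shape of a finger}

A \emph{finger} in $B_{s_0}$ is a pair $(D,v)$ with the following properties.
\begin{itemize}
\item $D$ is the epigraph of a radial function with $\min f=0$ and $f(r')\le f(r)+r-r'$ for $r'\le r$.
\item $v$ is $C^1$, vanishes on $D$, and is positive in $E$ near $\Gamma$.
\item $\Delta v=q1_E$, where $q=1$ on $D$.
\end{itemize}
Put $U=-\partial_zv$, so that $\Delta U=dx|_\Gamma-1_E\partial_zq$. Let $\xi(s)+\alpha(s)z$ be the $L^2(B_s)$ projection of $U$ on affine functions. Let $M,K,1/\alpha_*$ be large absolute constants, chosen in this order. A scale $s$ is \emph{good} if $0<\alpha(s)\le\alpha_*$ and
\begin{equation}\label{e:good}
D\cap B_s\subset\{r\le\alpha^{1/3}s\},\qquad \|U-\xi-\alpha z\|_s\le K\alpha s/|\log\alpha| .
\end{equation}
It is \emph{conical} if also $|\xi|\le\alpha s/(100M)$. We write $s_j=M^{-j}s_0$, $\xi_j=\xi(s_j)$ and $\alpha_j=\alpha(s_j)$.

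\begin{proposition}\label{p:shape}
Suppose $s_0$ is conical and $s_0|\nabla q|\le\alpha_0^{20}$. Then there is a first scale $s_c$ among the $s_j$ which is not conical. Write $\alpha_c=\alpha(s_c)$.
\begin{enumerate}
\item[(i)] The scales $s_1,\dots,s_c$ are good, and \eqref{e:good} holds for them with an extra factor $\frac12$ in both bounds. Those with $s_j>Ms_c$ satisfy $|\xi_j|\le\alpha_js_j/(200M)$. For $s_j>s_c$,
\[
\alpha_j-C\alpha_j/|\log\alpha_j|\le\alpha_{j+1}\le\alpha_j-\alpha_j^2/C .
\]
\item[(ii)] The slope is at most $C/\alpha_j$ on $\Gamma\cap\{s_{j+1}/8\le z\le s_j/4\}$, and at most $C/\alpha_c$ on $\Gamma\cap\{z\le s_c/4\}$.
\item[(iii)] On the axis below $D$, the maximum of $v$ is comparable to $\alpha_cs_c^2$. All points where $v$ exceeds half of its maximum lie at depth comparable to $s_c$.
\item[(iv)] Suppose also that $|\nabla^mq|\le\alpha_c^{20}(|X|+s_c)^{-m}$ for $1\le m\le4$. Then, for $r\le\alpha_0^2s_0$,
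\[
f_r\ge-\tfrac12,\qquad |\nabla^mf|\le\alpha_c^{-C}(r+s_c)^{1-m}\quad(m=2,3).
\]
If $q=1$ and $v\ge0$ on $\{z\ge0\}$, such bounds hold for every $m$ wherever $f\le s_0/8$.
\end{enumerate}
\end{proposition}

Note that (i) implies
\begin{equation}\label{e:alpha}
\exp\big(-\sqrt{\log^2\alpha_0+Cj}\big)\le\alpha_j\le(\alpha_0^{-1}+j/C)^{-1}.
\end{equation}

\begin{proof}
\emph{One step.} Suppose $s_j$ is conical. By induction $s_j|\nabla q|\le\alpha_j^{20}$. Lemma \ref{l:thin} approximates $U$ by an affine function at scale $s_{j+1}$, with error
\[
C(K/M+M^4)\,\alpha_js_{j+1}/|\log\alpha_j| .
\]
Our choice of $M$ and $K$ gives the second bound in \eqref{e:good} with $K/2$. The lemma also gives
\[
|\xi_{j+1}-\xi_j|+s_j|\alpha_{j+1}-\alpha_j|\le C\alpha_js_j/|\log\alpha_j| .
\]
Testing $\Delta U$ against a cutoff shows that the projection of $\Gamma\cap B_{s_j/2}$ has area at most $C\alpha_js_j^2$. If $(x,z)\in D\cap B_{s_{j+1}}$, the graph over the disc of radius $|x|$ lies in $B_{3s_{j+1}}$. Hence $|x|\le C\alpha_j^{1/2}s_j$, which gives the first bound in \eqref{e:good}.

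Lemma \ref{l:mono} applies with the plus sign in the cylinder $\{r\le r_0s_j,\ s_{j+1}/8\le z\le s_j/4\}$. It shows that $\{v>0\}$ is invariant under a downward cone of directions of aperture $\alpha_j/C$. This gives the slope bound. Consequently the projection of $\Gamma\cap\{s_j/8\le z\le s_j/4\}$ has area at least $\alpha_j^2s_j^2/C$. By Green's identity,
\[
s\,\alpha'(s)=\frac{15}{8\pi s^5}\int_{B_s}z\,(s^2-|X|^2)\,\Delta U .
\]
Since $z\ge0$ on $\Gamma$, integrating in $s$ gives $\alpha_j-\alpha_{j+1}\ge\alpha_j^2/C$. Finally, if $|\xi_j|>\alpha_js_j/(200M)$, then $s_{j+1}$ is not conical.

\emph{The last scale.} If all scales were conical, the origin would be the lowest point of $D$, and interior estimates would give $U<0$ on the axis below it. This contradicts $v>0$. So $s_c$ exists, and
\[
1/(100M)\le|\xi(s_c)|/(\alpha_cs_c)\le1/50 .
\]
If $\xi(s_c)<0$, Lemma \ref{l:mono} gives $\partial_zv\ge C'v$ with $C'>0$ near the lowest point of $D$. Then $v$ cannot decrease to zero as we move up to that point. Hence $\xi(s_c)>0$, and the lemma applies with the plus sign in
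\[
\{r\le r_0s_c,\ -s_c/(200M)\le z\le s_c/4\}.
\]
This completes (ii). At depths comparable to $s_j$, $U$ is pointwise close to $\xi_j+\alpha_jz$. Also $|U|\le C\alpha_cs_c$ in $B_{s_c/2}$. Integrating along the axis gives (iii).

\emph{Regularity.} We use the following form of the regularity theory for the obstacle problem \cite{Caf1,Caf2,Bl,KN}. Let $v_i\ge0$ solve $\Delta v_i=q_i1_{\{v_i>0\}}$ in $B_i$, with $q_i\to1$ in $C^4$ and with $0$ on the free boundary. Suppose $\{v_i=0\}\cap B_{10}$ contains a ball of fixed radius. Then a subsequence converges to a global solution whose zero set is convex, and the free boundaries converge in $C^3$ near $0$. When $q_i=1$, all higher derivatives are bounded as well.

We first check that $v\ge0$ at the points of the above cylinders with $r\le\alpha_0s_0/C$. Such a point is joined to $\Gamma$ by a vertical segment inside the cylinders, along which $-\partial_zv\ge C'v$. So $v\ge0$ there.

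Next we find balls in $D$. If $(x,f(x))\in\Gamma$, then $D$ contains a ball of radius $r/2$ within distance $3r$. For points near the axis, fix a small absolute $\theta_1$. We claim that $D\cap B_{s_*}\not\subset\{r\le\theta_1s_*\}$ for some $s_*\in[\alpha_c^3s_c,s_c]$. Otherwise, a few steps below $s_c$ the constant $\xi$ dominates, and \eqref{e:const} gives
\[
\|U\|_s\ge C^{-1}\alpha_cs_c(s/s_c)^{1/2}.
\]
But $\Delta v$ is bounded and $\nabla v=0$ on $D$, so $\|U\|_s\le Cs\log(2s_c/s)$. These bounds are incompatible at $s=\alpha_c^3s_c$, which proves the claim. By \eqref{e:good}, $s_*\ll s_c$.

We can now apply the regularity statement at scale $\max(r,s_*)$ around each point of $\Gamma$, provided $\alpha_*$ is small. This gives the derivative bounds. The limiting zero sets are convex and axisymmetric, so $f_r\ge-\frac12$.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{p:exist}
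Let $\alpha_0$ be a sufficiently small constant. There are fingers in $B_1$ with $q=1$, $f$ nondecreasing and $v\ge0$ on $\{z\ge0\}$, for which the scale $1$ is conical, $\alpha(1)\in[\alpha_0/2,2\alpha_0]$, and $s_c$ is arbitrarily small.
\end{proposition}

\begin{proof}
Let $\kappa=1/(1000M)$, and let $C_1$ be a large absolute constant. For $-C_1\alpha_0\le b\le\kappa^2\alpha_0/2$, put
\[
g=\frac{r^2}4-\frac{\alpha_0}2\Big(z^2-\frac{r^2}2\Big)+b .
\]
Given $z_*\in[-1,1]$, let $u$ be the smallest nonnegative superharmonic function in the slab $\{|z|<4\}$ such that $v=g+u\ge0$ on $\{z\ge z_*\}$. Let $D=\{v=0\}\cap\{z\ge z_*\}$.

The function $v$ is nondecreasing in $r$. Indeed, for $\lambda>0$, replace $v$ on $\{x_1<\lambda\}$ by the minimum of $v$ and its reflection in $\{x_1=\lambda\}$. This gives another competitor, which must equal $v$.

We have $D\subset\{g\le0\}\subset\{r\le C\sqrt{\alpha_0}\}$. With $K_0$ the modified Bessel function, comparison gives
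\[
0\le u\le C\alpha_0K_0(r/4)\cos(z/4)/|\log\alpha_0| .
\]
Since $u$ is superharmonic, it follows that $U=\alpha_0z+O(\alpha_0/|\log\alpha_0|)$ in $L^1$ on compact subsets of the slab.

Call $(b,z_*)$ \emph{admissible} if $v>0$ on $\{z=z_*\}$, and $D\cap\{z\le2\}$ is an epigraph whose lowest point has height $z_0\le2\kappa$. In this case $\Delta v=1_E$. The sign argument in the previous proof shows that $z_0\ge-\kappa$. So the scale $1$ around $(0,z_0)$ is conical. Moreover, $|U|\le C\alpha_0$ on the axis between $z=-\frac12$ and $z_0$, and $v=g+o(\alpha_0)$ at $(0,-\frac12)$. Therefore $b\ge-C\alpha_0$, with $C$ independent of $C_1$. We take $C_1=2C$.

The pair $(\kappa^2\alpha_0/2,0)$ is admissible. Indeed $g>0$ for $|z|<\kappa$. If $D$ did not meet $\{z\le2\kappa\}$, then $u$ would be harmonic and small near $(0,\frac32\kappa)$, and $v$ would be negative there. Lemma \ref{l:mono} shows that $D\cap\{z\le2\}$ is an epigraph.

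Suppose that $s_c\ge c_*>0$ for all admissible pairs. Given one, move $z_*$ to $z_0-s_c/(400M)$. This does not change $v$, and $v\ge\alpha_cs_c^2/C$ on the new plane. Now decrease $b$ by $\delta$. The new solution satisfies $v-\delta\le\tilde v\le v$. If $\delta$ is small depending only on $c_*$, then $\tilde v>0$ on $\{z=z_*\}$. The hypotheses of Lemma \ref{l:mono} also still hold in the finitely many balls used above, since $\tilde D\subset\{v\le\delta\}$. So $\tilde D$ is an epigraph, and the new pair is admissible. Repeating this contradicts the lower bound on $b$.
\end{proof}

\section{Setting up the bootstrap}\label{s:setup}

Fix $J\ge30$. We choose $\beta$ small depending on $J$, then $\gamma\ll\beta$, and then $\eta$ very small. Constants $C$ depend only on $J$. The blowup time will be $t=0$. We write
\begin{gather*}
\tau=-t,\qquad t_0=-\tau_0,\qquad \tau_0=\eta^\gamma,\qquad \eps=\eta\tau,\qquad \varkappa=\eta^{1/5}\tau^{3/5},\qquad R=\eta^{-10J},\\
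c=(\eta\tau^J)^{1/2},\qquad w=(r^2+c^2)^{1/2},\qquad A_k=\eta\tau^{J-k},\qquad g_k=\partial_t^kf .
\end{gather*}
In geometric statements the origin is placed at height $\min f$. Off $\Gamma$, we use $|X|$ in place of $r$ in the definition of $w$.

We need two kinds of small losses.
\begin{itemize}
\item $\Lambda$ denotes any quantity which is $\eps^{-o(1)}$ as $\eps\to0$ with $\gamma$ fixed.
\item $A\lesssim B$ means the following. For every $\delta>0$, we have $A\le(\eps^{-1}(1+w))^\delta B$ if $\gamma$ is small enough and then $\eta$ is small enough.
\end{itemize}
Thus $\Lambda\lesssim1$ and $\tau_0^{-C}\lesssim1$. We write $\phi\in\cS(m)$ if $w^i|\nabla^i\phi|\lesssim m(w)$ for every $i\ge0$.

\subsection{The initial state}

Take a finger from Proposition \ref{p:exist} with $s_c$ very small. Define $\eta$ by requiring the maximum in Proposition \ref{p:shape}(iii) to be $\eta^{1+\gamma J}R^{-2}$. Compose its graph with a fixed smooth nondecreasing function which is the identity on $[0,\frac1{10}]$ and constant on $[\frac18,\infty)$. Dilate by $R$, and call the result $f(t_0)$. We solve
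\begin{equation}\label{e:forced}
\partial_tf=\mathcal M(f)+F .
\end{equation}
The force $F$ is smooth, compactly supported, and vanishes after $t_1=t_0+\tau_0^{J+10}$. It only serves to prepare $f(t_1)$, which is the initial datum in Theorem \ref{t:main}.

By the energy estimates of \cite{CG}, $f$ minus a constant is smooth with values in every $H^k$, depends continuously on $F$, and exists as long as its $C^3$ norm is bounded. Applying the same estimates to the generator of the scaling symmetry shows that $(x\cdot\nabla)^mf$ has the same regularity for $m\ge1$. Since $f$ is radial, $(1+r)^{m+1}\nabla^m\partial_t^kf$ is then bounded and continuous in time for $m\ge1$. So the weighted norms below are continuous. The maximum principle \cite{CG2} gives $\operatorname{osc}f\le CR$.

\subsection{The parameters of the tip}

Let $\hat c=\eps^{-1/20}c$. Let $V$ be the second order Taylor polynomial of $N$ at $(0,f(t,0)+\hat c)$, minus $N$. Define
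\[
a_0(t)=\max_{0\le s\le\hat c}V(0,f(t,0)-s).
\]
Let $G$ be the Green function of $E$ with pole $P=(0,f(t,0)-2)$, extended by zero to $D$. Let $\psi\,dx$ be the corresponding harmonic measure. Fix a smooth bump $\omega\ge0$ with integral one and $\omega(0)>0$. With $\bar\tau=\min(\tau,\eta^\beta)$, set
\begin{gather*}
\rho=\eta^{3/10}\bar\tau^{J/2-1/5},\qquad \rho'=\eta^{1/4}\bar\tau^{J/2-1/4},\\
\ell(\phi)=\int\big(\rho^{-2}\omega(x/\rho)-\rho'^{-2}\omega(x/\rho')\big)\phi\,dx,\qquad a_k=\ell(g_k)/\ell(\psi)\quad(k\ge1).
\end{gather*}
Note that $c/\rho\le\eps^{1/5-C\beta}$ and $\eps^{-1/20}\rho\le\rho'\le\eps^{-1/4}c$. Let $a^\circ=\ell(\cdot)/\ell(\psi)$ and $\cL_0=\dv\cT_0$, both frozen at time $t_0$.

For $p=(p_0,\dots,p_{J-1})\in[-1,1]^J$, put
\[
\eta_p=\eta^{1+2\gamma p_0},\qquad a_k^*=\partial_t^k(\eta_p\tau^J).
\]

\begin{proposition}\label{p:force}
There are radial forces $F$, depending continuously on $p$ and supported in $(t_0,t_1)\times\{r\le\tau_0^{-C}\}$, with $\|F\|_{C^m}\le\eta\tau_0^{-C_m}$ and the following properties. Let $\partial_t\varphi=\cL_0\varphi+F$ with $\varphi(t_0)=0$, and let $b_k=a^\circ(\partial_t^k\varphi)$. Then:
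\begin{enumerate}
\item[(i)] on $[t_0,t_1]$, $|b_k|\le\eta\tau_0^{-C}$ for $k\le J$, and $|b_1|\le\eta\tau_0^{-3}$;
\item[(ii)] $b_k(t_1)=a_k^*(t_1)+(2\cdot4^{-k}p_k+o(1))\eta_p\tau_0^{J-k}$ for $1\le k<J$;
\item[(iii)] $b_J=a_J^*+o(\eta_p)$ on $[t_1,0]$.
\end{enumerate}
Here $o(1)$ refers to $\eta\to0$.
\end{proposition}

\subsection{The bootstrap assumptions}

For $k\ge1$ let
\begin{gather*}
\nu=\frac4{5J},\qquad \mu_k=(2k-1)\nu,\qquad \bar\mu_k=\min\Big(2,\frac{3k}J\Big),\\
m_k(w)=\eps^{-(2k-1)\beta}A_kw^{-2}+\eta^{1-\beta}\min(w^{-\mu_k},w^{-\bar\mu_k}).
\end{gather*}
We call the two terms of $m_k$ \emph{inner} and \emph{outer}. With $C_0$ large depending on $J$, we assume the following for $1\le k\le J$.
\begin{enumerate}
\item[(H1)] $f_r\ge-1$ and $|\nabla f|+w|\nabla^2f|+w^2|\nabla^3f|\le\eps^{-10\gamma}$. Also $r\le10^{-2}(z+\eps^{-10\gamma}c)$ on $D\cap\{z\le R^{1/2}\}$.
\item[(H2)] $\eps^{4\gamma}\le a_0/c^2\le\eps^{-4\gamma}$ and $|a_k|\le\eps^{-C_0\gamma}A_k$.
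\item[(H3)] $|\nabla g_k|\le m_k$.
\item[(H4)] $\|g_{J+1}\|_H\le\eta^{1-C_0\gamma}$.
\end{enumerate}
These hold strictly at $t_0$, by Proposition \ref{p:shape} and \eqref{e:initial} below. Moreover $a_0(t_0)=(1+o(1))\eta\tau_0^J$.

\begin{proposition}\label{p:main}
As long as (H1)--(H4) hold, (H1), (H3) and (H4) hold with room to spare. Furthermore, for some $\Lambda^{-1}\le\Theta(t)\le\Lambda$ and for $1\le k\le J$,
\begin{align}
&\dot a_0=\Theta a_1+O(\eps^{1/30}A_1),\qquad \dot a_k=a_{k+1}+O(\eps^{1/11}A_k/\tau),\label{e:ode}\\
&|a_k-b_k|\le\eta^{1+1/30}\ \text{ for }\tau\ge\eta^\beta,\qquad \int_{\{\tau\le\eta^\beta\}}|\dot a_J|\,dt\le\eta^{1+\beta/3}.\label{e:pred}
\end{align}
\end{proposition}

The functions $a_k$ are locally Lipschitz, and \eqref{e:ode} holds almost everywhere. The next four sections prove this proposition.

\section{Basic estimates}\label{s:basic}

\subsection{Smoothness at each scale}

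\begin{lemma}\label{l:smooth}
$\nabla f\in\cS(1)$.
\end{lemma}

\begin{proof}
We bound $\phi=\nabla^mf$ by induction on $m\ge4$. The bound holds at $t_0$. Suppose $w^{m-1}|\phi|$ reaches a new maximum at $(t,x_0)$, and let $d=w(x_0)/4$. Since $w$ decreases in time, $\partial_t|\phi|^2\ge0$ there. Split \eqref{e:muskat} with a smooth cutoff at $|h|=d$.

The far part has the form $b_1(x,f(x))+b_2(x,f(x))\cdot\nabla f(x)$, where $d^i|\nabla^ib_j|\lesssim1$. The logarithm at infinity is controlled by $\operatorname{osc}f\le CR$. At the maximum $|\nabla|\phi||\le C|\phi|/d$. So this part, and likewise $F$, contributes $\lesssim|\phi|^2/d+|\phi|d^{-m}$ to $\partial_t|\phi|^2$.

In the near part, put $\mathcal D=\int_{|h|\le d/2}|\delta_h\phi|^2|h|^{-3}dh$. The term in which all derivatives fall on the numerator has a positive kernel. By maximality it contributes at most $-\eps^{C\gamma}\mathcal D+C|\phi|^2/d$. We estimate the other terms by Taylor's formula. Since $m\ge4$, each contains at most one factor involving $\phi$. They are therefore
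\[
\lesssim d^{-1}\int_{|h|\le d}\frac{|\delta_h\phi|}{|h|^2}\,dh+\frac{|\phi|}d+d^{-m}\lesssim(\mathcal D/d)^{1/2}+\frac{|\phi|}d+d^{-m}.
\]
Smooth averages of $\phi$ over $|h|\sim s$ are $\lesssim d^{2-m}/s$, by integration by parts. Choosing $s$ so that they are below $|\phi(x_0)|/2$ gives $\mathcal D\gtrsim d^{m-2}|\phi(x_0)|^3$ whenever $d^{m-1}|\phi(x_0)|$ is large. Hence $\partial_t|\phi|^2<0$ unless $d^{m-1}|\phi(x_0)|\lesssim1$.
\end{proof}

In particular, Schauder estimates hold up to $\Gamma$ at scale $w$, with constants $\lesssim1$.

\begin{lemma}\label{l:multi}
Let $\nabla\phi_i\in\cS(w^{-\lambda_i})$ for $1\le i\le j$. Suppose $\lambda_i\ge0$, $\lambda=\sum\lambda_i>0$ and $\sum(\lambda_i-1)_+\le2$. Then $D^j\cB(f)[\phi_1,\dots,\phi_j]\in\cS(w^{1-\lambda})$.
\end{lemma}

\begin{proof}
Up to a constant, the integrand is $h|h|^{-2}\mathcal A^{(j)}(\delta_hf/|h|)\prod_i(\delta_h\phi_i/|h|)$. Where $|h|\le w/4$ we differentiate with $h$ fixed and estimate directly. Elsewhere we keep $y=x+h$ fixed and use
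\[
|\delta_h\phi_i|\lesssim w(y)^{1-\lambda_i}+w(x)^{1-\lambda_i}.
\]
The product of these bounds is integrable over $|y|\le4w$, up to a logarithm. For $|y|\ge4w$, replace each explicit $h$ by $y$. The integrand becomes odd in $y$, because $f$ and the $\phi_i$ are radial. The error carries an extra factor $w/|y|$, which makes it integrable with the stated bound.
\end{proof}

Since $\operatorname{osc}f\le CR$, interpolation gives $\nabla f\in\cS(R^\delta w^{-\delta})$ for small $\delta>0$. Differentiating \eqref{e:forced} gives
\begin{equation}\label{e:gk}
g_{k+1}=\dv(\cT g_k+Q_k)+\partial_t^kF .
\end{equation}
Here $Q_1=0$, and $Q_k$ is a sum of terms $D^j\cB(f)[g_{k_1},\dots,g_{k_j}]$ with $j\ge2$ and $\sum k_i=k$. Lemma \ref{l:multi} and induction give the crude bound $\nabla g_k\in\cS(c^{1-k}w^{-1})$.

We use this bound for interpolation. Suppose $|\nabla^i\phi|\lesssim\eps^{-C}w^{C-i}$ for all $i$, with $C$ independent of $i$. Then a bound $m(w)$, polynomial in $w$ and $\eps$, on $|\phi|$ or on its smooth averages at scale $w$ implies $\phi\in\cS(m)$. For instance, $\nabla g_k\in\cS(m_k)$.

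\subsection{The initial time and weak bounds}

At $t_0$, the function $v+N$ has Laplacian one in $B_{R/10}$, and it equals $N$ in $D$. Hence $|\nabla^mN|\le C_mR^{2-m}$ in $D\cap B_{R/20}$ for $m\ge3$. It follows that $\nabla g_1\in\cS(R^{-1/2}w^{-1/2})$. We now iterate \eqref{e:gk}, using the crude bound for all factors except one of highest index. Each step gains a power of $w$ until the exponent reaches $5/2$. Since $R^{-1/2}=\eta^{5J}$ beats the powers of $c$ that appear,
\begin{equation}\label{e:initial}
\nabla g_k(t_0)\in\cS\big(\eta^{10}(1+w)^{-\min(k-1/2,\,5/2)}\big),\qquad g_k(t_0)\in\cS\big(\eta^{10}(1+w)^{-\min(k-3/2,\,5/2)}\big),
\end{equation}
for $k\le J+1$. The second bound requires $k\ge2$.

Write $g_k=\bar g_k+\tilde g_k$, where $\bar g_k$ is the Taylor polynomial at $t_0$ of degree $J-k$, and $\bar g_{J+1}=0$. Then $\bar g_k$ obeys \eqref{e:initial}, and we call it negligible. Integrating (H4) in time and interpolating,
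\begin{equation}\label{e:weak}
\|\tilde g_k\|_H\lesssim\eta,\qquad \tilde g_k\in\cS(\eta w^{-3/2})\qquad(1\le k\le J+1).
\end{equation}

\subsection{Products}

Split each factor of $Q_k$ according to the two terms of $m_{k_i}$. Since $w\ge c$, an inner factor of index $k_i$ is at most $\eps^{-(2k_i-1)\beta}\tau^{-k_i}$. An outer factor is at most
\[
\eta^{1-\beta}c^{-\mu_{k_i}}\le\eta^{-\beta}\varkappa\,\tau^{-k_i}.
\]
If there are two or more inner factors, we keep two and bound the rest in this way. If there is exactly one, we keep it alone. If all factors are outer, we use $\sum\mu_{k_i}\le\mu_k-\nu$. For $2\le k\le J+1$ and $w\le1$, Lemma \ref{l:multi} gives
\begin{equation}\label{e:Q}
Q_k\in\cS\big(\eps^{-(2k-2)\beta}A_kc^2w^{-3}+\eps^{-C\beta}\varkappa A_kw^{-1}+\eta^{3/2}w^{1-\mu_k+\nu}\big).
\end{equation}
For $w\ge1$ we use the exponents $\bar\mu_{k_i}$, and we keep one outer factor in the mixed terms. This gives
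\begin{equation}\label{e:Qfar}
|Q_k|\lesssim\eta w\quad(k\le J),\qquad |Q_{J+1}|\lesssim\eps^{-C\beta}\varkappa A_{J+1}w^{-1-3/J}.
\end{equation}

\subsection{Inside the finger}

\begin{lemma}\label{l:interior}
Let $W$ be harmonic in $D\cap\{z<R^{1/2}\}$, with $|W|\lesssim R^2$ on the top. Suppose $W|_\Gamma\in\cS(m)$, where $m\ge R^{-1}w^3$ is a sum of powers $w^p$ with $|p|\le5$. Then $W\in\cS(m)$ in $D\cap B_{R^{1/4}}$.
\end{lemma}

\begin{proof}
Let $\zeta=z+\eps^{-10\gamma}c$. For $|p|\le20$, the function $\zeta^p-400r^2\zeta^{p-2}$ is superharmonic and comparable to $\zeta^p$ in the finger, by (H1). Use these barriers, with $p=20$ for the top, and then Schauder estimates.
\end{proof}

Apply this to $W=\nabla_xN-\frac b2x$, where $b$ is the value of $g_1$ at radius $s$. Its boundary values are $\dv^{-1}(g_1-F-b)$. The third derivatives of $N$ in $D$ are combinations of second derivatives of $W$. Evaluating at $w\sim s$, we get
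\begin{equation}\label{e:N3}
\nabla^3N\in\cS(m_1),\qquad \bu'\in\cS(w\,m_1)\qquad\text{in }D\cap B_{R^{1/4}} .
\end{equation}
For larger $w$ we use the formula
\begin{equation}\label{e:uprime}
\bu'_+=\frac1{4\pi}\,\mathrm{P.V.}\!\int\frac{h\,dh}{(|h|^2+(\delta_hf)^2)^{3/2}}+\frac{\nabla f}{2|n|^2}.
\end{equation}
Splitting the integral as in Lemma \ref{l:multi} gives $\bu_+\in\cS(1)$ and $\partial_t\bu'_+\in\cS(\eps^{-\beta}/\tau)$.

\section{Control of the geometry}\label{s:geometry}

Set $v=\cE N-N$ and $q=\Delta\cE N$. Then $(D,v)$ is a finger. Let $\varsigma=\eps^{1/10}\tau$. Since $m_1\le C\eps^{-\beta}/\tau$, \eqref{e:N3} gives
\begin{equation}\label{e:q}
\varsigma|\nabla q|+\sum_{m=1}^4w^m|\nabla^mq|\le\eps^{1/11}\quad\text{in }B_{M\varsigma},\qquad |V-v|+\hat c\,|\nabla(V-v)|\le\eps^{1/3}c^2\quad\text{in }B_{2\hat c}.
\end{equation}
So Proposition \ref{p:shape} applies below the scale $\varsigma$, once we know that this scale is conical. That information comes from earlier times.

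Let $U_s$ be $\partial_zN$ minus its first order Taylor polynomial at $(0,s)$. By \eqref{e:N3},
\begin{equation}\label{e:Us}
\|U-U_s\|_s+\|u[1]-U_s\|_s+[u[1]]_s\lesssim s^2m_1(s).
\end{equation}
In a frame rising with the velocity $b=g_1|_{r=s}$, we have $\partial_tN=-S(g_1-b)$. Hence $\|\partial_tU_s\|_s\lesssim s\,m_1(s)$. In this frame the height $\min f$ moves with speed $\lesssim\eps^{-\beta}c/\tau+s\,m_1(s)$. Integrating these bounds and (H3) from $t'$ to $t$ gives
\begin{equation}\label{e:transfer}
s^{-1}\|U_s(t)-U_s(t')\|_s+\sum_{m=0}^3r^{m-1}\big|\nabla^m(f(t)-f(t'))\big|\le\eps(t')^{1/4}
\end{equation}
for $r,s\ge\varsigma(t')^{11/10}$. Here the origin is at height $\min f$ at both times.

Let $s_j=M^{-j}R$. Define $t^j$ by $\varsigma(t^j)=s_j$, or $t^j=t_0$ if $s_j\ge\varsigma(t_0)$. We show by induction that at time $t^j$ the scale $s_j$ is conical, with the margins of Proposition \ref{p:shape}(i). When $t^j=t_0$ this follows from the construction of $f(t_0)$.

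For the inductive step, \eqref{e:alpha} gives $\alpha(s_j)\ge\Lambda^{-1}$. So the errors in \eqref{e:q}--\eqref{e:transfer} are below $\alpha(s_j)^{20}$. Thus $s_j$ stays conical on $[t^j,t^{j+1}]$, and Proposition \ref{p:shape} applies with top scale $s_j$. The errors are too small to affect \eqref{e:alpha}.

It remains to locate $s_c$. The depth at which $U$ changes sign on the axis is comparable to $s_c$. So $s_c$ varies by bounded factors on short time intervals. While $s_c\ll\hat c$, Proposition \ref{p:shape}(iii) and \eqref{e:q} show that $a_0$ is comparable to $\alpha_cs_c^2$. Then (H2) gives
\begin{equation}\label{e:sc}
\Lambda^{-1}a_0\le s_c^2\le\Lambda a_0,\qquad \eps^{3\gamma}c\le s_c\le\eps^{-3\gamma}c .
\end{equation}
Hence $s_c\ll\hat c$ persists. In particular $s_c\ll s_{j+2}$, which completes the induction.

We now collect the conclusions. Scales larger than $\varsigma$, and radii larger than $\varsigma^{11/10}$, are handled by \eqref{e:transfer}. At every scale $s_c\le s\le R^{1/2}$, the set $D\cap B_s$ lies in $\{r\le C\alpha(s)^{1/3}s\}$, where
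\begin{equation}\label{e:alphas}
C^{-1}\exp\big(-C\sqrt{\log(R/s)}\big)\le\alpha(s)\le C/\log(R/s).
\end{equation}
Here $\alpha(s)$ is taken from the nearest scale $s_j$, at time $\min(t,t^j)$. The slope at that scale is at most $C/\alpha(s)$. Also $f_r\ge-\frac34$, and
\begin{equation}\label{e:curv}
|\nabla^mf|\le\Lambda(r+s_c)^{1-m}\qquad(m=1,2,3).
\end{equation}
Together with \eqref{e:sc}, this improves (H1). Note that the relative width of the finger tends to zero with $\eta$, uniformly on the scales $s_c\le s\le R^{1/2}$.

\section{The time derivatives near the tip}\label{s:tip}

\subsection{Expansion of layer potentials}

For $1\le\lambda\le\tau_0^{-1}$, let $G_\lambda$ be the Green function of $E$ with pole at depth $2/\lambda$ below the tip. Let $\psi_\lambda dx$ be its harmonic measure. Thus $G=G_1$ and $\psi=\psi_1$.

The finger is thin, so $G_\lambda$ is close to the free Green function in $L^1(B_{1/\lambda})$. By \eqref{e:const}, on scales $s_c\le s\ll1/\lambda$ it is relatively close to a constant lying between $\lambda/\Lambda$ and $\lambda\Lambda$. It follows that
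\begin{equation}\label{e:hm}
\Lambda^{-1}\lambda s\le\int_{|x|\le s}\psi_\lambda\le\Lambda\lambda s\qquad(\Lambda s_c\le s\le1/(\lambda\Lambda)).
\end{equation}
For the upper bound, test $\Delta G_\lambda$ against a cutoff. For the lower bound, note that $G_\lambda$ vanishes on a ball of radius $s/\Lambda$ inside $B_s$. If its Laplacian had very small mass, it would be close in $L^1$ to a harmonic function bounded below, which is impossible.

In particular $\Lambda^{-1}\le\rho\,\ell(\psi)\le\Lambda$. Schauder estimates also give $\psi_\lambda\in\cS(\min(\lambda w^{-1},w^{-2}))$.

Fix $\bar s\ll1$ such that the right side of \eqref{e:Us} is at most $\alpha(s)^2s$ for $s_c\le s\le\bar s$. At $t_0$ any small $\bar s$ will do. In general we take $\bar s=\eps^\delta$ with $\delta$ arbitrarily small, so that powers of $1/\bar s$ are absorbed in $\lesssim$. On these scales $u[1]/(\alpha(s)s)$ is close to $z/s$ plus a bounded constant.

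\begin{lemma}\label{l:expand}
Let $u=u[\phi]$. Let $e(s)$ be a sum of boundedly many powers $s^p$ with $-1\le p\le2$. Suppose that
\[
\inf_{a,b}\|u-aG-b\,u[1]\|_{\bar s}\le e(\bar s),\qquad [u]_s+s^{-1}[u[1]]_s\,\|u\|_s\le e(s)\quad(s_c\le s\le\bar s).
\]
Then there are $a(s)$ and $b(s)$ such that, for $s_c\le s\le s'\le\bar s$,
\begin{gather*}
\|u-a(s)G-b(s)u[1]\|_s\le\Lambda e(s),\qquad |a(s)|+s|b(s)|\le\Lambda\|u\|_s,\\
|a(s)-a(s')|+s|b(s)-b(s')|\le\Lambda(e(s)+e(s')).
\end{gather*}
For $s\le\bar s/\Lambda$, smooth averages of $\phi-a(s)\psi-b(s)$ at scale $s$ are at most $\Lambda e(s)/s$.
\end{lemma}

\begin{proof}
Let $a(s),b(s)$ give the best approximation at scale $s$, and let $e_0(s)$ be the error. After normalization, $G$ and $u[1]$ are close to a basis of the affine functions. This gives the bound on $a(s)$ and $b(s)$.

Apply Lemma \ref{l:thin} with $p=0$ and a large ratio $M'$ to $\tilde u=u-aG-b\,u[1]$. Then replace $p'$ by the corresponding combination of $G$ and $u[1]$. This gives
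\[
e_0(s/M')\le(CM'^{-2}+o(1))\,e_0(s)+\Lambda e(s).
\]
Since $M'$ is arbitrary, iteration gives $e_0\le\Lambda e$. The increments of $a(s)$ and $b(s)$ over one step are at most $\Lambda e(s)$ and $\Lambda e(s)/s$, and we sum them. For the last claim, test $\Delta\tilde u$ against a bump in $x/s$ times a cutoff in $z/(\Lambda s)$.
\end{proof}

\subsection{Improving (H3)}

We prove by downward induction on $k\le J$ that, for $w\le1$,
\begin{equation}\label{e:star}
|\nabla g_k|\lesssim A_kw^{-2}\big(1+\eps^{-(2k-2)\beta}c/w\big)+\eta w^{-\mu_k+\nu}.
\end{equation}
Let $\phi=g_k$ if $k\ge2$, and $\phi=g_1-g_1|_{r=\tau}$ if $k=1$. By \eqref{e:T} and \eqref{e:gk}, the field $W=\nabla_xS\phi$ is harmonic in $D$ with boundary values
\[
W=Q_k-\dv^{-1}(g_{k+1}-\partial_t^kF)-\phi\,\bu'_+ .
\]
We claim that for $w\le1$
\begin{equation}\label{e:W}
W\in\cS\big(\eps^{-(2k-2)\beta}A_kc^2w^{-3}+\eps^{1/6}A_kw^{-1}+A_k/\tau+\eta w^{1-\mu_k+\nu}\big).
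\end{equation}
The first term is absent if $k=1$, and the third is absent if $k=J$. For $w\ge1$ the boundary values are $\lesssim\eta w^2$, by \eqref{e:weak} and \eqref{e:Qfar}.

The term $Q_k$ is covered by \eqref{e:Q}, and the force contributes $\lesssim\eta w$. If $k=J$, \eqref{e:weak} bounds $\dv^{-1}g_{J+1}$ by $\eta w^{-1/2}$. This suffices because $\mu_J-\nu\ge\frac32$. If $k<J$, we integrate \eqref{e:star} for $g_{k+1}$ from $w=1$ and get
\[
|\dv^{-1}g_{k+1}|\lesssim(A_k/\tau)(1+\eps^{-C\beta}c/w)+\eta w+\eta w^{2-\mu_{k+1}+\nu}.
\]
This suffices because $c/\tau\le\eps^{1/2}$.

For the last term we use $|\bu'_+|\lesssim w\,m_1$ and
\[
|\phi|\lesssim\eps^{-C\beta}A_k/w+\eta^{1-\beta}(w^{1-\mu_k}+\sigma_k),
\]
where $\sigma_1=\tau^{1-\nu}$ and $\sigma_k=1$ for $k\ge2$. (For $k=1$ and $w\ge\tau$, the term $A_1/\tau$ is absorbed by the outer one.) There are two regions.
\begin{itemize}
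\item Let $w\le\tau$. Then $w\,m_1\le\eps^{-C\beta}\varkappa$ and $\eta\tau^{k-1}(w^{1-\mu_k}+\sigma_k)\le C\varkappa$. So every product containing an inner term is below $\eps^{1/6}A_k/w$. The product of the outer terms is below $\eta w^{1-\mu_k+\nu}$.
\item Let $w\ge\tau$. If $k<J$, the outer terms dominate, up to $\eta^{-C\beta}$, and the same bound applies. If $k=J$, we use $|g_J|\lesssim\eta w^{-3/2}$ from \eqref{e:weak}. The product is then below $\eta w^{-1/2-\nu}\le\eta w^{1-\mu_J+\nu}$, since $J\ge30$.
\end{itemize}
This proves \eqref{e:W} on $\Gamma$, and Lemma \ref{l:interior} extends it to $D$.

The second derivatives of $S\phi$ in $D$ are combinations of first derivatives of $W$. This bounds $[u[\phi]]_s$. Next,
\[
\|u[\phi]\|_s\lesssim\int|\phi(y)|\min(s^{-1},s^2|y|^{-3})\,dy .
\]
With \eqref{e:Us}, this shows that $s^{-1}[u[1]]_s\|u[\phi]\|_s$ obeys $s$ times the bound just found for $\phi\,\bu'_+$. Finally, the approximation error at scale $\bar s$ does not see constants in $\phi$. It is $\lesssim\eta$ by \eqref{e:initial} and the $H$ bound in \eqref{e:weak}. So Lemma \ref{l:expand} applies with
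\begin{equation}\label{e:e}
e(s)\lesssim A_k\big(\eps^{-(2k-2)\beta}c/s+\eps^{1/6}+s/\tau\big)+\eta s^{2-\mu_k+\nu},
\end{equation}
with the same omissions as in \eqref{e:W}.

At the scales $\rho$ and $\rho'$ this is $\lesssim\eps^{1/10}A_k$. For the last term, use $\rho'\le\eta^{1/4}\tau^{J/2-1/4}$ and
\[
(J/2-1/4)(2-\mu_k)\ge J-k+k/5-1/10,\qquad 2-\mu_k\ge2/5 .
\]
Hence $|a_k-a(\rho)|\lesssim\eps^{1/10}A_k$. By interpolation,
\[
|\nabla(g_k-a_k\psi)|\lesssim(e(w)+\eps^{1/10}A_k)\,w^{-2}\qquad(w\le\bar s/\Lambda).
\]
For larger $w$ we use \eqref{e:weak}. For $k<J$ we have $A_ks/\tau\le A_k+\eta s^{2-\mu_k+\nu}$, as one checks separately for $s\le\tau$ and $s\ge\tau$. Together with (H2), this proves \eqref{e:star}.

The first term of \eqref{e:star} is much smaller than the inner term of $m_k$. If $w\le\tau^{1/10}$, the factor $w^\nu$ absorbs the loss in $\tau$, so the second term is much smaller than the outer term of $m_k$. If $w\ge\tau^{1/10}$, we go back to the time at which $\tau=\min(r^{10},\tau_0)$. At that time we use the previous case, or \eqref{e:initial}. We then integrate the bound for $\nabla g_{k+1}$ from \eqref{e:initial} and \eqref{e:weak}. The part coming from $\tilde g_{k+1}$ contributes at most $\eta^{1-\beta/2}\min(r^7,r^{-9/4})$. This improves (H3).

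\subsection{The equations for $a_k$}

For $k\ge1$,
\[
(\dot a_k-a_{k+1})\,\ell(\psi)=\dot\ell(g_k-a_k\psi)-a_k\,\ell(\partial_t\psi).
\]
The functional $\tau\dot\ell$ is a combination of smooth averages at the scales $\rho$ and $\rho'$, and it kills constants. So the first term is $\lesssim\eps^{1/10}A_k/(\tau\rho)$.

For the second term, fix the kernel of $\ell$ and let $\mathsf h$ be its harmonic extension to $E$. Then $\ell(\psi)=\mathsf h(P)$. Comparison with the Newtonian kernel and Schauder estimates give $|\nabla\mathsf h|\lesssim1/(\rho w(w+\rho))$. With $b=g_1|_{r=\rho}$, Hadamard's formula gives
\[
\ell(\partial_t\psi)=(g_1(0)-b)\,\partial_z\mathsf h(P)-\int_\Gamma(g_1-b)\,\partial_z\mathsf h\,\psi .
\]
By (H3),
\begin{equation}\label{e:psidot}
|\ell(\partial_t\psi)|\lesssim\eps^{-\beta}(c/\rho+\eps\rho^{-\nu})/(\tau\rho)\le\eps^{1/6}/(\tau\rho).
\end{equation}
This proves \eqref{e:ode} for $k\ge1$.

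For $a_0$ we work in the frame of the tip, where $\partial_tN=-\Phi$ with $\Phi=S(g_1-g_1(0))$. Let $X_*$ be a point where the maximum defining $a_0$ is attained. It lies at depth comparable to $s_c$, and $\partial_zV(X_*)=0$.

The derivative $\partial_tV$ is $\Phi$ minus its Taylor polynomial, up to an error from the motion of the base point. By \eqref{e:N3}, that error is $\lesssim\eps^{-\beta}\hat c^3/\tau^2$. By \eqref{e:W} with $k=1$ and \eqref{e:N3}, the Taylor polynomial differs from $\cE\Phi$ by at most $\eps^{1/20}A_1$ in $B_{2\hat c}$. Therefore
\[
\partial_tV(X_*)=u[g_1-g_1(0)](X_*)+O(\eps^{1/20}A_1).
\]
By \eqref{e:e} with $k=1$ and interior estimates, the main term is
\[
a_1G(X_*)+b\,u[1](X_*)+O(\eps^{1/11}A_1),\qquad |b|\lesssim\eps^{-\beta}c/\tau .
\]
Since $\partial_zV(X_*)=0$, \eqref{e:q} and \eqref{e:Us} give $|u[1](X_*)|\le\eps^{1/3}c$. Finally $\Lambda^{-1}\le G(X_*)\le\Lambda$. This proves the first equation in \eqref{e:ode}.

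\section{The highest derivative}\label{s:energy}

The source $Q_{J+1}$ is too large near the tip to be put in Lemma \ref{l:energy}. We remove that part by solving a stationary problem.

\begin{lemma}\label{l:inverse}
Let $\lambda=19/10$. For each radial field $Y\in\cS(w^{-\lambda})$ there is a unique $\cI\in\cS(w^{-\lambda})$ with $\cT_0\cI=Y$.
\end{lemma}

\begin{proof}
Let $X_\pm$ be the points at distance $c$ above and below the tip. Let $W$ be the decaying harmonic extension of $-Y$ to $D$. The function $x_1|X-X_-|^{-1-\lambda}$ is superharmonic for $x_1>0$. Using it as a barrier for $W_1$ gives $W\in\cS(w^{-\lambda})$. In $D$, define
\[
\Phi(x,z)=-\int_z^\infty(z'-z)\dv_xW(x,z')\,dz' .
\]
Then $\Phi$ is harmonic, $\nabla_x\Phi=W$, and $\Phi\in\cS(w^{1-\lambda})$. Extend $\Phi$ harmonically to $E$, using the superharmonic barrier $|X-X_+|^{1-\lambda}$. Let $\cI$ be the jump of $n\cdot\nabla\Phi$. Then $\Phi=S\cI$, and Schauder estimates give the bound. The same maximum principles give uniqueness.
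\end{proof}

\subsection{Improving (H4)}

Let $\chi$ be a smooth cutoff to $r\le c/\varkappa$, and abbreviate $A=\eps^{-C\beta}\eta/\tau$. By \eqref{e:Q} and \eqref{e:Qfar},
\begin{equation}\label{e:split}
\chi Q_{J+1}\in\cS(Acw^{-2}),\qquad \|(1-\chi)Q_{J+1}\|_{L^2}\lesssim A\varkappa .
\end{equation}
A time derivative of $\chi Q_{J+1}$ costs at most a factor $c^{-1/2}$. The only new term is $D^2\cB[g_1,g_{J+1}]$. By \eqref{e:weak}, $\nabla g_{J+1}\in\cS(c^{-1/2}\eta w^{-2})$, which is $c^{-1/2}$ times the inner bound for $\nabla g_J$.

Define $\cI$ by $\cT_0\cI=-\chi Q_{J+1}$. Since $\partial_t\cT_0=D^2\cB[g_1,\cdot]+\partial_t\bu'_+$, Lemmas \ref{l:multi} and \ref{l:inverse} give
\[
\cI\in\cS(Ac^{9/10}w^{-19/10}),\qquad \partial_t\cI\in\cS(Ac^{2/5}w^{-19/10}),\qquad \|\cI\|_H\lesssim Ac^{1/2}.
\]
The function $Z=g_{J+1}-\cI$ solves
\[
\partial_tZ=\dv\big(\cT Z+(1-\chi)Q_{J+1}-\cI\bu'_+\big)-\partial_t\cI+\partial_t^{J+1}F .
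\]
We have $c^{2/5}\le\varkappa$ and $\|\cI\bu'_+\|_{L^2}\lesssim A\varkappa$. Cutting off $\dv^{-1}\partial_t\cI$ at $r=1$, we can write $\partial_t\cI=\dv Y+Y'$ with $\|Y\|_{L^2}+\|Y'\|_{L^{4/3}}\lesssim A\varkappa$. The common bound $A\varkappa=\eps^{-C\beta}\eta^{6/5}\tau^{-2/5}$ is square integrable in time.

To apply Lemma \ref{l:energy}, let $b$ be the vertical component of $\bu_+$ at $r=\tau$. Split $\bu_+-be_z=\bu_1+\bu_2$ with a cutoff at that radius. By \eqref{e:N3}, and by $\bu_+\in\cS(1)$ for $w\ge R^{1/5}$,
\[
\|\bu_1\|_{L^\infty}\le\eps^{1/3},\qquad \|\nabla\bu_2\|_{L^\infty}\le(\eta/\tau)^{1/2}.
\]
The second bound is integrable in time. Gronwall's inequality and \eqref{e:initial} give
\begin{equation}\label{e:Z}
\sup_t\|Z\|_H^2+\int\Lambda^{-1}\|Z\|_{L^2}^2\,dt\le\eta^2\tau_0^{-C}.
\end{equation}
The right side comes from the force. This improves (H4) if $C_0$ is large.

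Moreover,
\[
|a_{J+1}|\lesssim\|Z\|_{L^2}+A(c/\rho)^{9/10}.
\]
By \eqref{e:Z} and Cauchy--Schwarz, the integral of this over $\tau\le\eta^\beta$ is $\lesssim\eta^{1+\beta/2}$. With \eqref{e:ode}, this proves the second part of \eqref{e:pred}.

\subsection{Comparison with the linear solution}

Let $\tau\ge\eta^\beta$. In this range, powers of $\tau$ and the variation of $w$ cost only $\eta^{-C\beta}$. The difference $Z'=g_J-\partial_t^J\varphi$ solves
\begin{gather*}
\partial_tZ'=\cL_0Z'+\dv\big(\hat Q-g_J\,\bu'_+(t_0)\big),\\
\hat Q=Q_J+\int_{t_0}^tD^2\cB(f(t'))[g_1(t'),g_J(t)]\,dt' .
\end{gather*}
The field $\hat Q$ and its time derivative obey the bounds that we used for $Q_{J+1}$. Also $|\bu'_+(t_0)|\lesssim\min(1,w/R)$, so the last term is negligible in $L^2$ by \eqref{e:initial} and \eqref{e:weak}. We repeat the previous argument with the frozen operator. There is now no force, so
\[
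\|Z'\|_H\le\eta^{6/5-C\beta}.
\]
The functional $\ell$ does not depend on time in this range, and the norm of $a^\circ$ on $H$ is at most $\Lambda\rho^{-1/2}\le\eta^{-3/20-C\beta}$. Hence $|a^\circ(g_J)-b_J|\le\eta^{21/20-C\beta}$. Integrating in time from \eqref{e:initial} gives the same bound for $k<J$. By \eqref{e:psidot}, $\ell(\psi)$ changes by a relative amount $O(\eta^{1/7})$. This proves the first part of \eqref{e:pred}, and completes the proof of Proposition \ref{p:main}.

\section{Preparing the initial data}\label{s:force}

We prove Proposition \ref{p:force}. Everything here is frozen at $t_0$, and $\|\cdot\|$ is the norm of $H$. By Lemma \ref{l:energy} and the Lax--Milgram theorem, $\cL_0$ generates a contraction semigroup, and $\|\phi\|_{L^2}^2\le\Lambda\|\phi\|\,\|\cL_0\phi\|$. Write $\mathsf A=-\cL_0$.

\emph{Step 1: an upper bound for $a^\circ$.} The function $\partial_zS\phi$ solves the Neumann problem in $D$ with data $\cL_0\phi$. So its gradient is bounded in $L^2(D)$ by $\|\mathsf A\phi\|$. The horizontal sections of $D$ are discs or planes. On them, the Hessian of a radial function is bounded in $L^2$ by its Laplacian. Therefore
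\begin{equation}\label{e:hess}
\|\nabla^2S\phi\|_{L^2(D)}\le C\|\mathsf A\phi\| .
\end{equation}
It follows that $[u[\phi]]_s\le\Lambda s^{1/2}\|\mathsf A\phi\|$ and $\|u[\phi]\|_s\le\Lambda s^{-1/2}\|\phi\|$. The quantity $[u[1]]_s$ is negligible at $t_0$. Lemma \ref{l:expand}, started at a scale comparable to $1/\lambda$, gives
\begin{equation}\label{e:abound}
|a^\circ(\phi)|\le\Lambda\big(\lambda^{1/2}\|\phi\|+\lambda^{-1/2}\|\mathsf A\phi\|\big)\qquad(1\le\lambda\le\tau_0^{-1}).
\end{equation}

\emph{Step 2: test functions.} In $D$, $S\psi_\lambda$ is minus the free Green function with pole at depth $2/\lambda$. So $\|\psi_\lambda\|\le\Lambda\lambda^{1/2}$ and $\|\mathsf A\psi_\lambda\|\le\Lambda\lambda^{3/2}$. By \eqref{e:hm}, $a^\circ(\psi_\lambda)\ge\lambda/\Lambda$. Put $i_0=2J+10$, and let $\Lambda_1$ be a large power of $\Lambda$. For $\lambda\ge\Lambda_1$ define
\[
\chi_\lambda=\Big(\frac{\mathsf A}{\mathsf A+\lambda/\Lambda_1}\Big)^{i_0}\Big(\frac{\Lambda_1\lambda}{\mathsf A+\Lambda_1\lambda}\Big)^{i_0}\frac{\psi_\lambda}{a^\circ(\psi_\lambda)} .
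\]
Apply \eqref{e:abound} at $\lambda/\Lambda_1$ and at $\Lambda_1\lambda$ to the parts removed by the two factors. Each factor changes $a^\circ$ by at most $\Lambda\Lambda_1^{-1/2}$. So $a^\circ(\chi_\lambda)$ is close to $1$, and we normalize it to be $1$. Also $\|\mathsf A^i\chi_\lambda\|\le\Lambda_2\lambda^{i-1/2}$ for $|i|\le i_0$, where $\Lambda_2$ is a power of $\Lambda_1$.

Let $\lambda_j=\Lambda_3^{j+1}$ and $\phi_j=\mathsf A^{-j}\chi_{\lambda_j}$ for $0\le j\le J$. The matrix $a^\circ(\mathsf A^i\phi_j)$, $0\le i,j\le J$, has ones on the diagonal. Its other entries are at most $\Lambda\Lambda_2\lambda_j^{i-j}$. For every permutation $\pi$ other than the identity, $\sum_jj(\pi(j)-j)\le-1$. So the determinant is close to $1$ if $\Lambda_3$ is a large power of $\Lambda_2$.

We can therefore choose a combination $\phi$ of the $\phi_j$, continuous in $p$, with the following properties. First, $a^\circ(\phi)=0$. Second, for $1\le k\le J$, $a^\circ(\cL_0^k\phi)$ is the value required of $b_k(t_1)$ in Proposition \ref{p:force}. Third, $\|\cL_0^k\phi\|\le\Lambda\eta_p$ for $k\le J+5$.

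\emph{Step 3: truncation.} Let $\zeta(X)$ vanish in $B_{R_1}$ and equal one outside $B_{2R_1}$. If $(\lambda+\mathsf A)\theta=\chi$, then
\[
(\lambda+\mathsf A)(\zeta\theta)=\zeta\chi-\dv Y-\nabla(\zeta|_\Gamma)\cdot\cT_0\theta,\qquad Y=\cT_0(\zeta\theta)-\zeta\cT_0\theta .
\]
Here $Y=-\nabla_x\Xi-S\theta\,\nabla_x\zeta$, where $\Xi=S(\zeta\theta)-\zeta S\theta$. The Laplacian of $\Xi$ is supported in $B_{2R_1}$ and has $L^2$ norm at most $\Lambda\|\theta\|/R_1$. The trace inequality then gives $\|Y\|_{L^2}\le\Lambda R_1^{-1/2}\|\theta\|$. By \eqref{e:hess} and the trace inequality, $\|\cT_0\theta\|_{L^2}\le\Lambda(\|\theta\|+\|\mathsf A\theta\|)$. Also $\|\nabla(\zeta|_\Gamma)\|_{L^4}\le\Lambda R_1^{-1/2}$. For the values of $\lambda$ used above, coercivity yields
\[
\|\zeta\theta\|\le\|\zeta\chi\|+\Lambda R_1^{-1/2}\|\chi\| .
\]
The $\phi_j$ are built from the $\psi_\lambda$ by finitely many resolvents, and $\psi_\lambda\lesssim w^{-2}$. Hence $\|\zeta\phi\|\le\eta_pR_1^{-1/3}$ when $R_1$ is a large power of $1/\tau_0$.

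Let $\sigma=t_1-t_0$. Mollify $(1-\zeta)\phi$ at scale $1/R_1$, with $R_1=\tau_0^{-C}$. We obtain $\phi^\sharp\in C_c^\infty$ with
\[
\|\phi^\sharp-\phi\|\le\eta_p\sigma^{J+5},\qquad \|\phi^\sharp\|_{C^m}\le\eta\tau_0^{-C_m}.
\]

\emph{Step 4: the force.} Let $F=\sigma^{-1}\vartheta((t-t_0)/\sigma)\,\phi^\sharp$, where $\vartheta\ge0$ is a bump in $(0,1)$ with integral one. Replacing $\phi^\sharp$ by $\phi$ changes each $b_k$, $k\le J$, by at most $\Lambda\eta_p\sigma^3$. To see this, let the time derivatives fall on $\vartheta$ in Duhamel's formula and use \eqref{e:abound} with $\lambda=1$.

With $\phi$ in place of $\phi^\sharp$, we have for $t\ge t_1$
\[
b_k(t)=a^\circ(\cL_0^k\phi)+O(\Lambda\eta_p(t-t_0)).
\]
This gives (ii) and (iii). On $[t_0,t_1]$ we have $|b_k|\le\Lambda\eta_p\sigma^{-k}$. Since $a^\circ(\phi)=0$, we also have $|b_1|\le\Lambda\eta_p$. This gives (i). \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

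On $[t_0,t_1]$, Proposition \ref{p:force}(i) and \eqref{e:pred} improve the bounds on $a_k$ in (H2). By \eqref{e:ode}, $a_0$ changes there by $o(\eta\tau_0^J)$. So the bootstrap closes on this interval. For $t\ge t_1$ define
\[
y_0=\frac{\log(a_0/a_0^*)}{\gamma|\log\eps|},\qquad y_k=4^k\,\frac{a_k-a_k^*}{\eta_p\tau^{J-k}}\quad(1\le k<J).
\]
Then $y_0(t_1)=2p_0/(1+\gamma)+o(1)$ and $y_k(t_1)=2p_k+o(1)$. By Proposition \ref{p:force}(iii) and \eqref{e:pred}, $a_J=a_J^*+o(\eta_p)$ for as long as the assumptions hold. If $y\in[-1,1]^J$, then (H2) holds strictly. By Proposition \ref{p:main}, the solution therefore continues and satisfies (H1)--(H4) until $y$ leaves this cube.

The flow of $y$ points strictly outward on the boundary of the cube. Suppose first that $|y_k|=1$ with $k\ge1$. By \eqref{e:ode},
\[
\frac d{dt}|a_k-a_k^*|\ge-(4^{-k-1}+o(1))\,\eta_p\tau^{J-k-1}.
\]
The threshold $4^{-k}\eta_p\tau^{J-k}$ decreases at the larger rate $(J-k)4^{-k}\eta_p\tau^{J-k-1}$.

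Next, $-a_1$ is comparable to $a_0^*/\tau$ in the cube. So $-\dot a_0$ lies between $\Lambda^{-1}a_0^*/\tau$ and $\Lambda a_0^*/\tau$. If $y_0=1$, then $-\dot a_0/a_0\le\Lambda\eps^\gamma/\tau$, which is much less than $J/\tau$. If $y_0=-1$, then $-\dot a_0/a_0\ge\Lambda^{-1}\eps^{-\gamma}/\tau$, which is much more than $J/\tau$. In both cases $|y_0|$ increases.

Suppose that for every $p$ there is a first time in $[t_1,0)$ at which $\max_k|y_k|\ge1$. By the outward crossing, this time depends continuously on $p$. The value of $y$ at that time defines a continuous map from $[-1,1]^J$ to $\R^J\setminus\{0\}$. On the boundary of $[-1,1]^J$ the exit time is $t_1$, and the map is close to $p\mapsto2p$. This contradicts Brouwer's theorem. So for some $p$ the solution exists on $[t_0,0)$ and satisfies (H1)--(H4).

For $t\ge t_1$ this solution solves the unforced equation \eqref{e:muskat}. We subtract its constant value at infinity and translate time, so that $T=-t_1$.

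We have $a_0\to0$ and $-\dot a_0=\tau^{J-1+o(1)}$. Hence $a_0=\tau^{J+o(1)}$, and $s_c=\tau^{J/2+o(1)}$ by \eqref{e:sc}. By \eqref{e:curv}, the curvature is at most $\Lambda/s_c$. It is at least $1/s_c$ somewhere, because $\Gamma$ has a lowest point and $D\cap B_{s_c}$ lies in a thin tube. This proves (a).

The slope at scale $s\ge s_c$ is at most $C/\alpha(s)$. Together with \eqref{e:alphas} and \eqref{e:transfer}, this proves (b).

By (H3) and interpolation, all spatial derivatives of $g_1$ are integrable in time away from the origin. This and (b) give the convergence in (c). Finally, for small $r\ge s_c$, the point $(x,f(x))$ lies at a height $s$ above $\min f$ with $r\le C\alpha(s)^{1/3}s$. By \eqref{e:alphas}, $\alpha(s)\to0$ as $s\to0$. Letting $t\to T$ gives the last claim of (c). \qed

\end{document}
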